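# Quartic Lifespan and Nonlinear Instability for Gravity–Capillary Vortex Sheets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional two-phase Euler equations with gravity, surface tension and constant background shear, in the linearly stable regime. For data of size $\varepsilon$ in an unweighted Sobolev space, Li, Roulley and Scrobogna proved existence up to time $c\varepsilon^{-1}$. We show that solutions keep their size and follow the linear flow up to time $\varepsilon^{-4}$ if the Weber number is below $5\sqrt2/8$, and up to time $\varepsilon^{-2}$ in the whole stable range, in both cases modulo a power of $|\log\varepsilon|$. Both exponents and the threshold are optimal for this statement. We also show that no global bound holds: for every stable choice of parameters, Sobolev norms can grow by any prescribed factor in time $O(\varepsilon^{-4})$. In particular, the flat interface is nonlinearly unstable. One-phase gravity–capillary water waves are included.

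## 1. Presentation of the problem and main contributions

Two irrotational ideal fluids of densities $\rho^->\rho^+\ge0$ lie below and above a graph $x_3=\eta(t,x)$, $x\in\mathbb R^2$. We choose units in which $\rho^-+\rho^+$, $(\rho^--\rho^+)g$ and the surface tension all equal $1$. In a suitable Galilean frame the velocities at infinity are $U^\pm\mathbf e$, where $\mathbf e$ is a horizontal unit vector, $U^+=\rho^-U$ and $U^-=-\rho^+U$.

Let $\psi^\pm$ be the traces of the perturbed potentials, let $\psi=\rho^-\psi^--\rho^+\psi^+$, and let $G(\eta)$ be the Dirichlet–Neumann operator of $\{x_3<\eta\}$. The equations are

$$
\begin{aligned}
\eta_t+U^\pm\partial_{\mathbf e}\eta&=\mp G(\mp\eta)\psi^\pm,\\
\psi_t+\eta-\nabla\cdot\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}&=\sum_\pm\pm\rho^\pm\big(U^\pm\partial_{\mathbf e}\psi^\pm+\mathcal B(\mp\eta,\psi^\pm)\big),
\end{aligned}\tag{1.1}
$$

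where

$$\mathcal B(\eta,\psi)=\frac12|\nabla\psi|^2-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}.$$

This is the system of [LRS], whose unknown $\tilde\psi$ is $2\psi$. Their Atwood–Weber number and stable parameter set become

$$\mathsf W=\tfrac12\rho^+\rho^-U^2,\qquad \mathcal S_{\rm st}=\{(\rho^+,U):0\le\rho^+<\tfrac12,\ \mathsf W<1\}.$$

The case $\rho^+=0$ is the one-phase problem.

### 1.1 Functional setting

Set

$$\omega(\xi)=\sqrt{|\xi|+|\xi|^3-2\mathsf W(\xi\cdot\mathbf e)^2},\qquad \alpha=|\xi|^{-1/2}\omega,\qquad z=\alpha(D)\eta+i|D|^{1/2}\psi .$$

Since $\alpha\approx1+|\xi|$, the condition $z\in H^s$ means $\eta\in H^{s+1}$ and $|D|^{1/2}\psi\in H^s$. The linearized flow is $e^{-it\omega}=e^{-it\omega(D)}$.

We write $f=\int\hat f(\xi)e^{ix\cdot\xi}d\xi$, $\langle f,g\rangle=\operatorname{Re}\int f\bar g$ and $\|f\|_{\mathcal A}=\|\hat f\|_{L^1}$. For vectors, $\hat\xi=\xi/|\xi|$ and $u\wedge v=\det(u,v)$. The letters $M,N$ denote elements of $2^{\mathbb Z}$, $P_M$ is a Littlewood–Paley projection, and $\langle M\rangle=\max(1,M)$. Implicit constants are uniform on compact subsets of $\mathcal S_{\rm st}$.

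### 1.2 Main results

Let $\mathsf W_*=5\sqrt2/8\approx0.884$ and $\mathsf W_{**}=5\sqrt{10}/16\approx0.988$.

**Theorem 1.1 (Long-time well-posedness).** *There is $s_0$ with the following property. Let $s\ge s_0$ and let $K\subset\mathcal S_{\rm st}$ be compact. Put $p=4$ if $\mathsf W<\mathsf W_*$ on $K$, and $p=2$ otherwise. There are $\varepsilon_0,C>0$ such that, for all parameters in $K$ and all data with $\|z_0\|_{H^s}\le\varepsilon\le\varepsilon_0$, system (1.1) has a unique solution*

$$z\in C([-T,T];H^s)\cap C^1([-T,T];H^{s-3/2}),\qquad T=\varepsilon^{-p}|\log\varepsilon|^{-C}.$$

*For $|t|\le T$,*

$$\|z(t)\|_{H^s}\le C\|z_0\|_{H^s},\qquad \|z(t)-e^{-it\omega}z_0\|_{H^{s-4}}\le\frac{\varepsilon}{|\log\varepsilon|}.\tag{1.2}$$

If $\psi_0\in L^2$, then $\psi(t)\in L^2$, because $\psi_t\in H^{s-1}$. Thus Theorem 1.1 contains the well-posedness theorem of [LRS], whose Sobolev index is $s+\frac34$.

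One would like to take $T=\infty$ in the first estimate of (1.2). This is impossible.

**Theorem 1.2 (Nonlinear instability).** *Fix any parameters in $\mathcal S_{\rm st}$ and $s>3$. There is $r_0>0$ such that, for every $A>1$, there is $C_A$ with the following property. For each $0<\varepsilon\le r_0/A$ there is a Schwartz datum with $\|z_0\|_{H^s}+\|\psi_0\|_{L^2}\le\varepsilon$ for which no solution $z\in C([0,C_A\varepsilon^{-4}];H^s)$ satisfies $\sup_t\|z(t)\|_{H^s}\le A\varepsilon$.*

For $s\ge s_0$ and small $r_0$, Theorem 1.1 continues the solution while its norm is at most $r_0$, so the norm does exceed $A\varepsilon$. The choice $A=r_0/\varepsilon$ gives arbitrarily small data whose solutions leave a fixed ball of $H^s$.

**Theorem 1.3 (Optimality of the threshold and of the exponent 2).** *Let $\mathsf W_*\le\mathsf W<1$ and $p=3$, or let $\mathsf W=\mathsf W_{**}$ and $p=2$. Let $s\geq2$. There are $c,C>0$ such that, for all small $\varepsilon$, there is a datum with $\|z_0\|_{H^s}\le\varepsilon$ for which no solution satisfies $\|z(t)-e^{-it\omega}z_0\|_{H^2}\le c\varepsilon$ on $[0,C\varepsilon^{-p}]$.*

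**Remark 1.4.** We do not know whether the logarithm in $T$ can be removed. Theorem 1.3 concerns only the second estimate in (1.2), and for $\mathsf W\ge\mathsf W_*$, $\mathsf W\ne\mathsf W_{**}$, it places the best exponent between $2$ and $3$. Theorem 1.2 excludes global small-data bounds but does not assert that singularities form.

### 1.3 Ideas of the proof

**Three-wave interactions.** Transversal interactions are controlled by the nonlinear Loomis–Whitney inequality [BCW, BHT, KS]. As in [BHHT], we combine it with a measure bound near the set where the three group velocities are collinear. Three free waves of unit energy then interact with strength at most $T^{1/4}$ in time $T$. The required nondegeneracy holds exactly when $\mathsf W<\mathsf W_*$.

**The quasilinear loss.** We use frequency-dependent time intervals, as in [IKT]. At frequency $N$ we cut $[0,T]$ into $N^{3/2}$ intervals on which the solution is almost linear. An energy built from the Hessian of the Hamiltonian changes on each of them by a small multiple of $N^{-3/2}$. The count closes because of a gain $N^{-1/8}$ in the trilinear estimate and a gain $N^{-1/2}$ of the cubic symbol at resonance. The latter is the depletion found in [DIPP] for one fluid.

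**The instability.** Long gravity waves push a weak wave up a chain of collinear resonances. Cascades along finite resonant chains go back to [CKSTT], and our couplings are those of the perfect state transfer chain [CDEL]. A relative energy argument [D] compares the true and approximate solutions in $L^2$.

### 1.4 Previous results

**The one-phase problem.** Deng, Ionescu, Pausader and Pusateri [DIPP] proved global regularity for gravity–capillary waves with localized data. On $\mathbb T^2$, for almost every surface tension, the lifespan is at least $\varepsilon^{-5/3+}$ by [IP], and at least $c\varepsilon^{-2}$ by Feola, Montalto and Murgante [FMM]. Pure gravity waves have no three-wave resonances. For them, unweighted data on $\mathbb R^2$ give almost global solutions by Zheng [Zh], and global solutions with uniform bounds by Ifrim, Pineau and Tataru [IPT]. Theorem 1.2 shows that such bounds fail once surface tension is added. The three-wave approximation was justified in [SW]. Growth of Sobolev norms was proved in [LMMT] for two-dimensional periodic gravity waves with constant vorticity, by a different mechanism.

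**The two-phase problem.** The Hamiltonian structure is described in [BB]. Local theories with surface tension are given in [AM, SZ, L]. The closest result is the lifespan $c\varepsilon^{-1}$ of [LRS]. We know of no earlier bound beyond this scale for (1.1) with unweighted data on $\mathbb R^2$, even when $\rho^+=0$.

### 1.5 Structure of the paper

Section 2 gives the Hamiltonian formulation, Section 3 describes the resonances, and Section 4 contains the trilinear estimates. The three theorems are proved in Sections 5, 6 and 7. No estimate from [LRS] is used.

## 2. Recasting (1.1) as a scalar Hamiltonian equation

Write $u^+=u$ and $u^-=\bar u$. For $\xi_1+\xi_2+\xi_3=0$ and signs $\iota_j$, put

$$\tau_j=\iota_j\omega(\xi_j),\qquad\tau_j^\pm=\tau_j-U^\pm\xi_j\cdot\mathbf e,\qquad\gamma_{ij}=\rho^-\tau_i^-\tau_j^--\rho^+\tau_i^+\tau_j^+ .$$

For $0<\nu\le1$, let $\|f\|_{Z_\nu}=\|f\|_{L^\infty}+\nu\|f\|_{H^2}$.

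**Proposition 2.1 (Structure of the nonlinearity).** *For small $z$, system (1.1) is equivalent to*

$$\partial_tz=-i\omega(D)\nabla H(z),\qquad \nabla H(z)=z+\mathcal N(z),\qquad\mathcal N(z)=\sum_{n\ge2}\mathcal N_n(z,\dots,z).\tag{2.1}$$

*The $\mathcal N_n$ are real-multilinear and translation invariant, and the forms $\langle\mathcal N_n(u_1,\dots,u_n),u_{n+1}\rangle$ are symmetric. Moreover:*

*(i) Let $Z=\mathcal A$ or $Z=H^r$, $r>1$, with $\Lambda=1$, or let $Z=Z_\nu$, with $\Lambda=\log(2+1/\nu)$. For $X\in\{L^2,Z\}$,*

$$\|\mathcal N_n(u_1,\dots,u_n)\|_X\le(C\Lambda)^{Cn}\|u_1\|_X\prod_{j\ge2}\|u_j\|_Z.\tag{2.2}$$

*(ii) The form $\mathcal T(u_1,u_2,u_3)=\langle\mathcal N_2(u_1,u_2),u_3\rangle$ equals $(2\pi)^2\sum_\iota\iint m\prod_j\widehat{u_j^{\iota_j}}(\xi_j)\,d\xi_1d\xi_2$, where*

$$m=\frac{\Gamma}{16\,\alpha(\xi_1)\alpha(\xi_2)\alpha(\xi_3)},\qquad\Gamma=\sum_{i<j}(1+\hat\xi_i\cdot\hat\xi_j)\gamma_{ij}.\tag{2.3}$$

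*Proof.* **Part 1 (The Dirichlet–Neumann operator).** Call a Fourier multiplier between Hilbert spaces *admissible* if its symbol satisfies $\|\partial^a\mu(\xi)\|\lesssim_a|\xi|^{-|a|}$.

In the variable $y=x_3-\eta(x)$, the Dirichlet integral has coefficient matrix $1+Q$, with

$$Q=\begin{pmatrix}0&-\nabla\eta\\-\nabla\eta^{\mathsf T}&|\nabla\eta|^2\end{pmatrix}.$$

Let $Ef=\nabla_{x,y}|D|^{-1/2}e^{y|D|}f$, which is an isometry into $L^2(\{y<0\})$. Let $\mathbb P$ be the orthogonal projection onto gradients of functions vanishing at $y=0$. The gradient of the harmonic extension of $\psi$ is $(1+\mathbb PQ)^{-1}E|D|^{1/2}\psi$. Hence

$$G(\eta)=|D|^{1/2}\mathsf g(\eta)|D|^{1/2},\qquad\mathsf g(\eta)=1+E^*Q(1+\mathbb PQ)^{-1}E.$$

Both $E$ and $\mathbb P$ are multipliers in $x$. They are admissible, since their symbols are smooth for $\xi\ne0$ and homogeneous of degree zero up to unitary dilations in $y$.

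**Part 2 (The Hamiltonian).** Put

$$\mathsf n^\pm=\mathsf g(\mp\eta)^{-1},\qquad a=|D|^{-1/2}\eta_t,\qquad b^\pm=U^\pm|D|^{-1/2}\partial_{\mathbf e}\eta.$$

By Zakharov's formula [Z], $\mathcal B$ is the $\eta$-gradient of $\frac12\langle G(\eta)\psi,\psi\rangle$. Thus (1.1) is the Euler–Lagrange system of

$$\sum_\pm\frac{\rho^\pm}2\langle\mathsf n^\pm(a+b^\pm),a+b^\pm\rangle-\mathcal V,\qquad\mathcal V=\int\Big(\frac{\eta^2}2+\sqrt{1+|\nabla\eta|^2}-1\Big),$$

and the conjugate momentum is $\psi$. With $q=|D|^{1/2}\psi$, $\mathsf m=\sum\rho^\pm\mathsf n^\pm$ and $c=\sum\rho^\pm\mathsf n^\pm b^\pm$, the Legendre transform is

$$H=\tfrac12\langle\mathsf m^{-1}(q-c),q-c\rangle-\tfrac12\sum_\pm\rho^\pm\langle\mathsf n^\pm b^\pm,b^\pm\rangle+\mathcal V.$$

Since $\sum\rho^\pm U^\pm=0$ and $\sum\rho^\pm(U^\pm)^2=2\mathsf W$, the quadratic part of $H$ is $\frac12\|z\|_{L^2}^2$. Hamilton's equations are (2.1).

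**Part 3 (Multilinear bounds).** The functions $\nabla\eta$, $q$, $b^\pm$ are admissible multipliers applied to $\operatorname{Re}z$ or $\operatorname{Im}z$. Expand the Neumann series and take adjoints. Then $\mathcal N_n$ is the symmetrization of at most $C^n$ terms, each composed of $O(n)$ admissible multipliers and pointwise bilinear maps from a fixed finite list.

Each $Z$ is an algebra and $L^2$ is a $Z$-module, also for Hilbert-valued functions. An admissible multiplier has norm $O(\Lambda)$ on $Z$. For $Z_\nu$, this holds because each dyadic piece with $\nu\le M\le1/\nu$ has a uniformly integrable kernel, while the other frequencies contribute $O(\nu\|f\|_{H^2})$ in $L^\infty$. This proves (2.2).

**Part 4 (The cubic term).** The linear term of $G(\eta)$ is $-\nabla\cdot\eta\nabla-|D|\eta|D|$, see [CS]. With $\Psi^\pm=|D|^{-1/2}(q+b^\pm)$, the cubic part of $H$ is therefore

$$\tfrac13\mathcal T(z,z,z)=\sum_\pm\mp\frac{\rho^\pm}2\int\eta\big(|\nabla\Psi^\pm|^2-(|D|\Psi^\pm)^2\big).$$

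The component $z^\iota$ contributes $\widehat{z^\iota}/2\alpha$ to $\hat\eta$, and $-i\tau^\pm|\xi|^{-1}$ times this quantity to $\hat\Psi^\pm$. Symmetrization gives (2.3). ∎

## 3. Resonances at the trivial state

Let $\Phi=\tau_1+\tau_2+\tau_3$, $v_j=\iota_j\nabla\omega(\xi_j)$, $\tau_j''=\iota_j\omega''(\xi_j)$ and $r_j=|\xi_j|$. A *resonance* is a zero of $\Phi$ with all $\xi_j\ne0$. It is *total* if $v_1=v_2=v_3$.

For $\{i,j,k\}=\{1,2,3\}$, put $w_i=v_i-v_k$, $w_j=v_j-v_k$, $e=(v_i-v_j)^\perp$, and

$$\Delta=w_i\wedge w_j,\qquad\mathcal K_k=(\tau_i''e)\wedge w_j-w_i\wedge(\tau_j''e),\qquad\mathcal H_k=(w_i\wedge\tau_i''e)(w_j\wedge\tau_j''e).$$

The number $|\Delta|$ does not depend on $k$. Up to sign, $\mathcal K_k$ is the Jacobian of $\xi_i\mapsto(\Phi,\Delta)$ at fixed $\xi_k$. This section proves the following result.

**Proposition 3.1 (Geometry of the resonant set).**

*(i) If $\mathsf W<\mathsf W_*$, then at every resonance at least one of the numbers $\Delta,\mathcal K_k,\mathcal H_k$ is nonzero.*

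*(ii) If $\mathsf W<1$, then at every total resonance $\max r_j\le2$, and $\det\tau_j''\ne0$ for some $j$.*

*(iii) A total resonance with collinear frequencies and $r_3=r_1+r_2$ has $r_1r_2=1/6$. Such a resonance exists when $\mathsf W=\mathsf W_{**}$.*

We need two formulas. Let $r=|\xi|$, let $\vartheta$ be the angle from $\mathbf e$ to $\xi$, and set

$$F=r+r^3,\qquad h=\frac1r+3r,\qquad\beta=3r^4+6r^2-1.$$

Differentiating $\omega^2=F-2\mathsf W(\xi\cdot\mathbf e)^2$ twice gives, in the frame $(\hat\xi,\hat\xi^\perp)$,

$$2\omega\omega''=\begin{pmatrix}\beta/2F&0\\0&h\end{pmatrix}-\frac{\mathsf W}{F\omega^2}\,n\otimes n,\qquad n=\big((r^3-r)\cos\vartheta,\,2F\sin\vartheta\big).\tag{3.1}$$

Along a ray, $\omega$ equals $\omega_w(r)=\sqrt{r+r^3-2wr^2}$, with $w=\mathsf W\cos^2\vartheta$. For $\Sigma=r_1+r_2$ and $\mathsf p=r_1r_2$, expansion gives

$$4\omega_w^2(r_1)\omega_w^2(r_2)-\big(\omega_w^2(\Sigma)-\omega_w^2(r_1)-\omega_w^2(r_2)\big)^2=\mathsf p\,\mathcal R,$$

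where

$$
\begin{aligned}
\mathcal R&=4(1-\mathsf p)^2+(4-9\mathsf p)\Sigma^2-8w\Sigma(1-2\mathsf p)\\
&=4(1-2\mathsf p)(1+\Sigma^2-2w\Sigma)-\mathsf p(r_2-r_1)^2 .
\end{aligned}\tag{3.2}
$$

By Heron's factorization, $\mathcal R=0$ exactly at collinear resonances. Also, $\mathcal R>0$ exactly when the three values of $\omega_w$ satisfy the strict triangle inequalities.

**Lemma 3.2.** *The matrix $\omega''$ is definite for $r\ge1$. If $\mathsf W<\mathsf W_*$, it is definite for $r\ge1/\sqrt2$, and it never vanishes.*

*Proof.* From (3.1),

$$8\omega^4\det\omega''=h(\beta-8\mathsf Wr^3)\cos^2\vartheta+\beta(h-4\mathsf W)\sin^2\vartheta .$$

The functions $h/4$ and $\beta/8r^3$ increase for $r\ge1/\sqrt2$. They equal $\mathsf W_*$ and $\frac{11}{10}\mathsf W_*$ at $r=1/\sqrt2$, and both equal $1$ at $r=1$. This proves the claims on definiteness.

If $\beta\ne0$, (3.1) is an invertible matrix minus a matrix of rank at most one, so it is nonzero. If $\beta=0$, then $r<0.4$ and $h>3.7>4\mathsf W_*$. The lower right entry of (3.1) is then positive, because $F\sin^2\vartheta\le\omega^2$. ∎

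**Lemma 3.3.** *If $\mathsf W\le0.9$, then $r_j\ge1/\sqrt2$ for at least two frequencies of every resonance.*

*Proof.* Let $r_1\le r_2\le r_3\le r_1+r_2$ with $r_2<1/\sqrt2$, and put $\tilde\omega=\omega_{0.9}$. The difference $\omega^2(\xi)-\tilde\omega^2(|\xi|)$ is a nonnegative quadratic form. By Minkowski's inequality, it is enough to show that the numbers $\tilde\omega_j=\tilde\omega(r_j)$ satisfy the strict triangle inequalities.

We have $\tilde\omega(r)\ge0.44r$ and $(\tilde\omega^2)'\ge-0.08$. The derivative is negative only on an interval $(r_-,r_+)$ with $r_->0.43$, so $\tilde\omega'\ge-\frac14$. For $i<j$ and $k$ the third index, it follows that

$$\tilde\omega_i\le\tilde\omega_j+\tfrac14r_k<\tilde\omega_j+\tilde\omega_k.$$

It remains to bound $\tilde\omega_3$. Put $d=r_2-r_1$. In (3.2) we have

$$1-2\mathsf p>2r_2d,\qquad1+\Sigma^2-1.8\Sigma\ge0.19,\qquad\mathsf pd^2\le r_2d/8.$$

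Thus $\mathcal R>0$, and $\tilde\omega(r_1+r_2)<\tilde\omega_1+\tilde\omega_2$. The maximum of $\tilde\omega$ on $[r_2,r_1+r_2]$ is attained at an endpoint or at an interior point $r_-$. In the latter case the inequality just proved, and monotonicity on $[0,r_-]$, give

$$\tilde\omega(r_-)<\tilde\omega(r_--r_2)+\tilde\omega_2\le\tilde\omega_1+\tilde\omega_2.\qquad∎$$

*Proof of Proposition 3.1.* At a total resonance with common velocity $v$,

$$h(r_j)\xi_j-4\mathsf W(\xi_j\cdot\mathbf e)\mathbf e=2\tau_jv,\qquad\text{so}\qquad\sum h(r_j)\xi_j=0.$$

**Part 1 (Noncollinear total resonances).** Here all $h(r_j)$ equal one number $h$. The matrix $h-4\mathsf W\mathbf e\otimes\mathbf e$ maps the plane into a line. Hence $h=4\mathsf W$ and $v\perp\mathbf e$. Thus all $r_j<1$, and Lemma 3.3 forces $\mathsf W\ge\mathsf W_*$. In particular $h'(r_j)\ne0$, since $\min h=2\sqrt3<4\mathsf W_*$. Moreover,

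$$2\tau_j\tau_j''=\frac{h'(r_j)}{r_j}\,\xi_j\otimes\xi_j+(h-2|v|^2)\,\mathbf e^\perp\otimes\mathbf e^\perp .$$

If $h=2|v|^2$, then $\tau_j^2=2\mathsf W(\xi_j\cdot\mathbf e^\perp)^2$. This says $r_j+r_j^3=2\mathsf Wr_j^2$, which is impossible. So $\tau_j''$ is invertible whenever $\xi_j\cdot\mathbf e\ne0$, and this holds for some $j$.

**Part 2 (Collinear total resonances).** With $r_3=r_1+r_2$, the relation $\sum h(r_j)\xi_j=0$ reads $\mathsf p=1/6$. By (3.2), $r_1\ne r_2$, so $(\mathsf p,\Sigma)$ are local coordinates. Both $\mathcal R$ and its gradient must vanish. At $\mathsf p=1/6$,

$$\mathcal R=\tfrac{25}9+\tfrac52\Sigma^2-\tfrac{16}3w\Sigma.$$

This has a double root only if $\Sigma=\sqrt{10}/3$ and $w=\mathsf W_{**}$. Since $r_3=\Sigma\in(1,2)$, Lemma 3.2 completes (ii).

At these values we also have $\partial_{\mathsf p}\mathcal R=-8(1-\mathsf p)-9\Sigma^2+16w\Sigma=0$. Exactly one factor in Heron's formula vanishes, so its gradient vanishes too. On the axis $\mathbb R\mathbf e$ the transverse velocities are zero. This proves (iii).

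**Part 3 (Proof of (i)).** By Parts 1 and 2, the resonance is not total. By Lemmas 3.2 and 3.3, two of the $\tau_j''$ are definite. Suppose $\Delta=0$.

If the velocities are distinct, choose $k$ so that $\tau_i''$ and $\tau_j''$ are definite. The vectors $w_i,w_j$ are nonzero and orthogonal to $e$, so $\mathcal H_k\ne0$. If two velocities agree, label them so that $v_k=v_i$ and $\tau_i''$ is definite. Then $\mathcal K_k=\pm\tau_i''e\cdot e\ne0$. ∎

## 4. Trilinear toolkit

For a function $\mu$ on $\{\xi_1+\xi_2+\xi_3=0\}$, let $\|\mu\|_{\mathcal M}$ be the $L^1(\mathbb R^4)$ norm of its inverse Fourier transform. It bounds the corresponding trilinear form on $L^\infty\times L^2\times L^2$, in any order. Define also

$$\mathcal I_\delta(\mu)=\sup_{\lambda\in\mathbb R}\ \sup_{\|F_j\|_{L^2}=1}\iint_{|\Phi-\lambda|\le\delta}|\mu|\prod_j|F_j(\xi_j)|\,d\xi_1d\xi_2,\qquad\mathcal I_\delta(\mathcal U)=\mathcal I_\delta(1_{\mathcal U}).$$

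Given dyadic $N_1,N_2,N_3$, put $M=\min N_j$ and $N=\max\langle N_j\rangle$. Let $m_{\mathbf N}$ be $m$ multiplied by smooth dyadic cutoffs equal to $1$ on the supports of the $P_{N_j}$.

**Proposition 4.1 (Decomposition of the cubic symbol).** *Let $p$ be as in Theorem 1.1. There is an absolute constant $C_*$ such that, for all signs and all $\delta>0$, we have $m_{\mathbf N}=m^{\rm r}+\Phi m^{\rm n}$, with $m^{\rm r},m^{\rm n}$ independent of $\delta$ and*

$$\|m_{\mathbf N}\|_{\mathcal M}\lesssim(M/N)^{1/2},\qquad\|\Phi m^{\rm n}\|_{\mathcal M}\lesssim\langle M\rangle^{C_*}N^{-1/2},\tag{4.1}$$

$$\|m^{\rm n}\|_{\mathcal M}\lesssim\langle M\rangle^{C_*}\min(N^{-1}M^{-1/2},N^{-1/2}),\tag{4.2}$$

$$\mathcal I_\delta(m^{\rm r})\lesssim\langle M\rangle^{C_*}N^{-9/8}\big(\delta^{3/4}+\delta^{1-1/p}\log(2+1/\delta)\big).\tag{4.3}$$

The function $\omega$ is semialgebraic in $(\xi,\mathsf W)$. We use two facts from [BCR]. First, a positive semialgebraic function of $R$ is at least $R^{-C}$ for large $R$. Second, the number of isolated points in a fibre of a semialgebraic family of maps is uniformly bounded. Hence the area formula applies with bounded multiplicity to all the maps below.

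**Lemma 4.2.** *Let $\vartheta>0$ and $\{i,j,k\}=\{1,2,3\}$.*

*(a) If $|\Delta|\ge\vartheta$ on $\mathcal U$, then $\mathcal I_\delta(\mathcal U)\lesssim\delta\vartheta^{-1/2}$.*

*(b) If $|\mathcal K_k|\ge\vartheta$ on $\mathcal U$, then $\mathcal I_\delta(\mathcal U)\lesssim\delta^{3/4}\vartheta^{-1/4}$.*

*(c) If $|v_i-v_j|\ge\vartheta$ and $|\xi_i|\le\varrho$ on $\mathcal U$, then $\mathcal I_\delta(\mathcal U)\lesssim(\delta\varrho/\vartheta)^{1/2}$.*

*(d) Suppose $|\mathcal H_k|\ge1/R$ at a point, $R\ge2$, and the first three derivatives of the $\tau_j$ are bounded by $R$ within distance $1/R$ of it. Then the ball $\mathcal U$ of radius $R^{-C}$ about this point satisfies $\mathcal I_\delta(\mathcal U)\lesssim R^{C'}\delta^{3/4}$, with absolute $C,C'$.*

*Proof.* Take $k=3$ and $F_j\ge0$. By Cauchy–Schwarz in $\xi_3$, the square of the integral defining $\mathcal I_\delta$ is at most

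$$\int_{\mathcal D}F_1F_2F_1'F_2'\,d\xi_3d\xi_1d\xi_1'.\tag{4.4}$$

Here $\mathcal D$ consists of the pairs of points of $\mathcal U\cap\{|\Phi-\lambda|\le\delta\}$ with the same $\xi_3$, and primes refer to the second point.

(a) At fixed $(\xi_1,\xi_1')$, the map $\xi_3\mapsto(\Phi,\Phi')$ has Jacobian $|w_2\wedge w_2'|$. Hence $\int_{\mathcal D}|w_2\wedge w_2'|(F_1F_1')^2\lesssim\delta^2$. We argue in the same way with $(\xi_2,\xi_2')$, $(\xi_1,\xi_2')$ or $(\xi_2,\xi_1')$ fixed. Cauchy–Schwarz gives

$$\int_{\mathcal D}(J_1+J_2)F_1F_2F_1'F_2'\lesssim\delta^2,\tag{4.5}$$

where $J_1^2=|w_1\wedge w_1'||w_2\wedge w_2'|$ and $J_2^2=|w_1\wedge w_2'||w_2\wedge w_1'|$. The Plücker relation gives $|\Delta\Delta'|\le J_1^2+J_2^2$, which proves (a).

(b), (c) If all sections at fixed $\xi_3$ have area at most $\sigma$, then (4.4) is at most $\sigma$. In (c), the area formula for $\Phi$ and one coordinate of $\xi_i$ gives $\sigma\lesssim\delta\varrho/\vartheta$. In (b), it gives $\sigma\lesssim\delta t/\vartheta$ on $\{|\Delta|\le t\}$. Apply (a) on the complement and take $t=(\delta\vartheta)^{1/2}$.

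(d) We may assume that $\delta$ is below a fixed negative power of $R$. Put $\zeta=\xi_1'-\xi_1=\xi_2-\xi_2'$. On $\mathcal D$, Taylor's formula gives

$$|(v_1-v_2)\cdot\zeta|\lesssim\delta+R|\zeta|^2.$$

Both $|v_1-v_2|$ and the two factors of $\mathcal H_3$ are bounded below by a power of $1/R$. If $|\zeta|\ge\delta^{1/2}$, then $\zeta$ is almost parallel to $e$, and $J_1\ge R^{-C}|\zeta|$. By (4.5), this part of (4.4) is $O(R^C\delta^{3/2})$. If $|\zeta|<\delta^{1/2}$, then $\zeta$ lies in a rectangle of area $O(R^C\delta^{3/2})$. The inequality $2F_1F_2F_1'F_2'\le(F_1F_2)^2+(F_1'F_2')^2$ gives the same bound. ∎

*Proof of Proposition 4.1.* Order the frequencies so that $M=N_1\le N_2\le N_3\lesssim N_2$. A *symbol of size $B$* is a function satisfying $|\partial_{\xi_1}^a\partial_{\xi_2}^b\mu|\lesssim BM^{-|a|}N_3^{-|b|}$ on the dyadic block. After the cutoffs, its $\mathcal M$ norm is $O(B)$.

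The function $1+\hat\xi_2\cdot\hat\xi_3=\frac12|\hat\xi_2+\hat\xi_3|^2$ has size $(M/N_3)^2$, and $\tau_j^\pm$ has size $N_j^{1/2}\langle N_j\rangle$. By (2.3), $m$ has size $(M/N)^{1/2}$. This is the first bound in (4.1). Choose constants $c_0\ll1\ll A_1\ll A_0$.

**Part 1 (Nonresonant blocks).** Suppose $MN\le c_0$.

- If $N_3\gg M$ and $\iota_2=\iota_3$, then $|\Phi|\approx N_3^{1/2}N$.
- If $N_3\gg M$ and $\iota_2=-\iota_3$, then $\tau_2+\tau_3$ has size $MNN_3^{-1/2}\ll M^{1/2}$, so $|\Phi|\approx M^{1/2}$.
- If $N_3\lesssim M$, then after rescaling $\Phi$ is close to $\sum\iota_j|\xi_j|^{1/2}$, which does not vanish.

In each case $1/\Phi$ has size $M^{-1/2}$, and we take $m^{\rm r}=0$. We do the same when $N>A_0\langle M\rangle$ and $\iota_2=\iota_3$, since then $|\Phi|\approx N^{3/2}$.

**Part 2 (Balanced blocks).** Suppose $MN>c_0$ and $N\le A_0\langle M\rangle$. Then $1/R\le r_j\le R$ for some $R\approx\langle M\rangle$, and losses of powers of $R$ are allowed. Since $\mathcal I_\delta(m_{\mathbf N})\lesssim R$, only $\delta\le1$ matters.

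Let $p=4$. Take the minimum of $|\Phi|+|\Delta|+\sum_k(|\mathcal K_k|+|\mathcal H_k|)$ over $1/R\le r_j\le R$ and $\mathsf W\le\mathsf W_*-1/R$. It is positive by Proposition 3.1(i), and semialgebraic in $R$. Hence it is at least $R^{-C}$, with $C$ absolute. Put $m^{\rm r}=m_{\mathbf N}\chi(10R^C\Phi)$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ near $0$. Then (4.1) and (4.2) hold. The support of $m^{\rm r}$ is covered by polynomially many balls, on each of which Lemma 4.2(a), (b) or (d) applies with polynomial constants. This gives (4.3).

Let $p=2$. Where $\max r_j\ge3$, repeat the argument with $|\Phi|+\sum|v_i-v_j|$ and $\mathsf W\le1-1/R$, using Lemma 4.2(c). The remaining region is compact, and Lemma 4.2(c) applies near each of its resonances that is not total. Near a total resonance some $\tau_j''$ is invertible. Stationary phase and $TT^*$ then bound the corresponding free wave in $L^2(|t|\le1/\delta;L^\infty)$ by $\log^{1/2}(2+1/\delta)$. Majorize $1_{|\Phi-\lambda|\le\delta}$ by $\delta\int\theta(\delta t)e^{it(\Phi-\lambda)}dt$, with $\theta\in C_c^\infty(-1,1)$. Hölder's inequality gives $\mathcal I_\delta\lesssim\delta^{1/2}\log(2+1/\delta)$.

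**Part 3 (High–low blocks).** From now on $N>A_0\langle M\rangle$ and, by conjugation, $\iota_3=-\iota_2=1$. Write $\zeta=\xi_1$, $\xi=\xi_2$ and $\iota=\iota_1$. Then

$$\Phi=\omega(\xi+\zeta)-\omega(\xi)+\iota\omega(\zeta),\qquad\Delta=\pm u\wedge n,$$

where $u=\nabla\omega(\xi+\zeta)-\nabla\omega(\xi)$ and $n=\nabla_\zeta\Phi$.

Suppose $MN\ge A_1$. Then $|n|\approx N^{1/2}$, and

$$\pm\mathcal K_2=\big(\omega''(\xi+\zeta)n^\perp\big)\wedge n+u\wedge\big(\omega''(\xi+\zeta)+\iota\omega''(\zeta)\big)n^\perp .$$

The first term has modulus $\approx N^{1/2}$. The second is $O(M^{-1/2}\langle M\rangle)\ll N^{1/2}$. By Lemma 4.2(b), the whole block has $\mathcal I_\delta\lesssim\delta^{3/4}N^{-1/8}$.

Let $\beta_1=\rho^-\tau_1^--\rho^+\tau_1^+$. In the following errors we suppress powers of $\langle M\rangle$. We have $\beta_1=O(M^{1/2})$ and $\gamma_{1j}=\beta_1\tau_j+O(N)$, and the $\gamma_{23}$ term of $\Gamma$ is $O(N)$. Hence

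$$\Gamma=-2\beta_1|\xi|^{3/2}\,\hat\zeta\cdot\hat\xi+O(N),\qquad\Phi=\tfrac32|\xi|^{1/2}\,\zeta\cdot\hat\xi+O(M^{1/2}).$$

It follows that

$$\Gamma=-\frac{4\beta_1|\xi|}{3|\zeta|}\,\Phi+O(N).$$

The first term defines $m^{\rm n}$, a symbol of size $N^{-1}M^{-1/2}$, while $\Phi$ has size $N^{1/2}M$. The remainder satisfies $|m^{\rm r}|\lesssim\langle M\rangle^CN^{-1}$. This proves (4.1)–(4.3).

**Part 4 (Long wave–short wave blocks).** Finally suppose $c_0<MN<A_1$, so that $m$ has size $N^{-1}$. Write $\zeta=y/|\xi|$, with coordinates $(y_1,y_2)$ in the frame $(\hat\xi,\hat\xi^\perp)$. As $|\xi|\to\infty$ we have, smoothly and uniformly for $|y|\approx1$,

$$|\xi|^{1/2}\Phi\to\varphi=\tfrac32y_1+\iota|y|^{1/2},\qquad|\xi|\,u\wedge n\to-y_2\Big(\frac94+\frac{3\iota y_1}{8|y|^{3/2}}\Big).$$

On $\{\varphi=0\}$ we have $|y|\ge\frac49$. There the bracket equals $\frac94-\frac1{4|y|}>0$, and $\partial_1\varphi=\frac32-\frac1{3|y|}\ge\frac34$. So the two limits have nonzero Jacobian at their common zeros.

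By compactness there is $c>0$ such that, for large $A_0$, the following holds on $\{|\Phi|\le cN^{-1/2}\}$: we have $|n|\approx N^{1/2}$, and at each point either $|\mathcal K_2|\gtrsim N^{1/2}$ or $|\Delta|\gtrsim N^{-1}$. On the first set, Lemma 4.2(b) gives $\delta^{3/4}N^{-1/8}$. On the second, (a) and (c) give $\delta N^{1/2}$ and $\delta^{1/2}N^{-3/4}$, whose geometric mean is again $\delta^{3/4}N^{-1/8}$.

Take $m^{\rm r}=m_{\mathbf N}\chi(N^{1/2}\Phi/c)$. Since $N^{1/2}\Phi$ has size $1$, the symbol $m^{\rm n}$ has size $N^{-1/2}\approx N^{-1}M^{-1/2}$. ∎

For a Hilbert-valued function on an interval $I$, let $\operatorname{var}_Ig$ be the supremum of $(\sum\|g(t_i)-g(t_{i-1})\|^2)^{1/2}$ over partitions of $I$. Set $\|g\|_{V^2(I)}=\sup_I\|g\|+\operatorname{var}_Ig$.

**Lemma 4.3.** *Let $B(t)$ be a $C^1$ family of bounded bilinear forms on $L^2$. For every $h>0$,*

$$\Big|\int_I\dot B(g,g')\,dt\Big|\lesssim\big(h^{-1/2}\|B\|_{L^2(I)}+h^{1/2}\|\dot B\|_{L^2(I)}\big)\|g\|_{V^2(I)}\|g'\|_{V^2(I)}.$$

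*Proof.* Normalize $g$ and $g'$. If $|I|\le h$, use Cauchy–Schwarz. Otherwise cut $I$ into intervals $I_i$ of length between $h/2$ and $h$, and freeze $g,g'$ at their left endpoints. By Cauchy–Schwarz in $t$ and in $i$, the error is $O(h^{1/2}\|\dot B\|_{L^2})$. Summation by parts bounds the frozen sum by a constant times $(\sum\|B(t_i)\|^2)^{1/2}$, where $t_i$ are the endpoints. Finally, $\sup_{I_i}\|B\|^2\lesssim h^{-1}\|B\|_{L^2(I_i)}^2+h\|\dot B\|_{L^2(I_i)}^2$. ∎

## 5. Modified energy estimates and proof of Theorem 1.1

Put $s_k=3k/2$ and $\ell=k+3$. Take $k$ so large that $s_k-2\ge\ell+2$ and $\ell\ge C_*+20$. Set

$$L=|\log\varepsilon|,\qquad\kappa=L^{-C_0},\qquad T=(\kappa/\varepsilon)^p,\qquad\nu=\varepsilon^4,$$

where $C_0$ will be large. We write $X\lessapprox Y$ if $X\le CL^CY$ with $C$ independent of $C_0$. Let $\|f\|_{Z^{(j)}}=\sum_{|a|\le j}\|\partial^af\|_{Z_\nu}$.

We first study the truncated equation

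$$\partial_tz=\mathcal J\nabla H(z),\qquad\mathcal J=-i\omega(D)\Pi_R,\qquad\Pi_R=1_{|D|\le R},\qquad R\ge1/\nu.\tag{5.1}$$

It is an ordinary differential equation in $\Pi_RL^2$, and it conserves $H$. Since $\|(1-\Pi_R)f\|_{L^\infty}\lesssim\nu\|f\|_{H^2}$, the operator $\Pi_R$ is bounded on $Z_\nu$. All estimates below are uniform in $R$.

### 5.1 Short intervals

A solution of (5.1) on $[0,T']$, $T'\le T$, is *controlled* if

$$\|e^{it\omega}z\|_{V^2([0,T'];H^{s_k-2})}\le4\varepsilon.$$

Put

$$b_z(t)=\sum_M\max(M^{-1/2},M^\ell)\|P_Mz(t)\|_{L^\infty}+\nu\|z(t)\|_{H^{\ell+2}}.$$

**Lemma 5.1.** *A controlled solution satisfies $\|z\|_{Z^{(\ell)}}\lesssim b_z\lesssim\varepsilon$ and $\|b_z\|_{L^2(0,T')}\lesssim\kappa$.*

*Proof.* The first claim follows from Bernstein's inequality. It implies the second when $p=2$.

Let $p=4$. On an annulus, the functions $\omega(M\xi)/(M^{1/2}\langle M\rangle)$ form a precompact family in $C^\infty$. By Lemma 3.2 their Hessians do not vanish, and neither do those of the limits $|\xi|^{1/2}$ and $|\xi|^{3/2}$. A partition of unity and van der Corput's lemma give

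$$\|e^{-it\omega}P_M\|_{L^1\to L^\infty}\lesssim M^{5/4}|t|^{-1/2}.$$

By $TT^*$, $\|e^{-it\omega}P_Mf\|_{L^4L^\infty}\lesssim M^{5/8}\|f\|_{L^2}$. The embedding $V^2\subset U^4$ of [KT, HHK] extends this bound to continuous $f(t)$, with $\|f\|_{V^2}$ on the right. Summing over $M$ gives $\|b_z\|_{L^2}\lesssim T^{1/4}\varepsilon=\kappa$. ∎

Fix two controlled solutions $z,z'$, possibly equal. Let $b=b_z+b_{z'}$, and let $v$ denote $z$ or $z+z'$. Call an interval $I\subset[0,T']$ *$N$-short* if

$$\frac{|I|}T+\frac1{\kappa^2}\int_Ib^2\le N^{-3/2}.$$

For $N\geq1$, every subinterval of $[0,T']$ splits into $O(N^{3/2})$ $N$-short intervals. For $N'\le N$, an $N'$-short interval splits into $O((N/N')^{3/2})$ of them.

For a dyadic triple, with $M,N$ as in Section 4, put

$$\varpi=\min\{1,(T\min(M,1)/N)^{1/2}\}.$$

Only triples whose two largest entries are comparable contribute to $\mathcal T$. Summing over these,

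$$\sum\varpi\langle M\rangle^{-1}\lesssim L^2.\tag{5.2}$$

**Proposition 5.2 (Short-time trilinear estimate).** *Let $N_1,N_2,N_3$ be in any order, let $I$ be $N$-short, and let $g_j$ have Fourier support in that of $P_{N_j}$. Then*

$$\Big|\int_I\mathcal T(P_{N_1}v,e^{-it\omega}g_2,e^{-it\omega}g_3)\,dt\Big|\lessapprox\kappa\,\varpi\,N^{-3/2}\langle N_1\rangle^{-10}\|g_2\|_{V^2(I)}\|g_3\|_{V^2(I)}.$$

*The same holds if an admissible multiplier is applied to $P_{N_1}v$.*

*Proof.* Fix the signs and normalize $g_2,g_3$. An admissible multiplier preserves all the bounds on $P_{N_1}v$ used below. On $I$,

$$\|b\|_{L^2}\le\kappa N^{-3/4},\qquad\|b\|_{L^1}\le\kappa T^{1/2}N^{-3/2}.$$

If $\varpi<1$, the first bound in (4.1) already proves the claim. So assume $N\le T$. Put $g_1=e^{it\omega}P_{N_1}v$ and use Proposition 4.1.

**Part 1 (The resonant symbol).** Let $G_j=1_Ig_j$. The definition of the variation gives

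$$\|G_j(\cdot+h)-G_j\|_{L^2_{t,x}}^2\lesssim|h|\|g_j\|_{V^2}^2.$$

Hence the time Fourier transform $\tilde G_j(\lambda)$ has $L^2$ norm $O(\mu^{-1/2}\|g_j\|_{V^2})$ on $|\lambda|\ge\mu$. Also $\|\tilde G_j(\lambda)\|_{L^2}\lesssim T\|g_j\|_{V^2}$. Therefore

$$\int_{|\lambda|\le2T^{10}}\|\tilde G_j(\lambda)\|_{L^2}\,d\lambda\lesssim L\|g_j\|_{V^2}.$$

Insert a smooth cutoff $\chi_I$ adapted to $I$ and equal to $1$ on it. Then split each $G_j$ smoothly at time frequency $T^{10}$. By Bernstein's inequality, the terms containing a high part contribute $O(\langle M\rangle^{C_*+1}T^{-4}\|g_1\|_{V^2})$, which is acceptable.

The remaining term is a superposition of forms with symbol $m^{\rm r}\tilde\chi_I(\Phi-\lambda)$, where $|\tilde\chi_I(x)|\lesssim|I|(1+|I||x|)^{-2}$. By (4.3) with $\delta=1/|I|$, it is

$$\lessapprox\langle M\rangle^{C_*}N^{-9/8}\big(|I|^{1/4}+|I|^{1/p}\big)\,\varepsilon\langle N_1\rangle^{-\ell}.$$

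Since $|I|\le TN^{-3/2}$, the bracket is $O(T^{1/p}N^{-3/8})$. This is the required bound.

**Part 2 (The nonresonant symbol).** Let $B(t)$ be the bilinear form in $(g_2,g_3)$ with symbol $m^{\rm n}e^{-it\Phi}$ and first entry $g_1(t)$. Let $B_1(t)$ be the same form with first entry $\dot g_1(t)$. We must estimate $\int_I(\dot B-B_1)(g_2,g_3)$.

By (4.2), $\|m^{\rm n}\|_{\mathcal M}\lesssim\langle N_1\rangle^{C_*+1}N^{-1}N_1^{-1/2}$, whether or not $N_1=M$. By (5.1) and (2.2),

$$\|e^{-it\omega}\dot g_1\|_{L^\infty}\lessapprox N_1^{1/2}\langle N_1\rangle^{1-\ell}b^2.$$

Together with (4.1), these give, up to the factor $\langle N_1\rangle^{-10}$,

$$\|B\|\lesssim N^{-1}b,\qquad\|B_1\|\lessapprox N^{-1}b^2,\qquad\|\dot B\|\lessapprox N^{-1/2}b.$$

The integral of $\|B_1\|$ is acceptable. Lemma 4.3 with $h=N^{-1/2}$ bounds the rest by $N^{-3/4}\|b\|_{L^2(I)}\le\kappa N^{-3/2}$, up to logarithms and the same factor. ∎

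**Lemma 5.3.** *Let $w\in C^1([0,T'];\Pi_RL^2)$ solve*

$$\partial_tw=\mathcal J\Big(w+\sum_{N_1,N_2}c_{N_1N_2}\mathcal N_2(P_{N_1}v,P_{N_2}w)+F\Big),\qquad|c_{N_1N_2}|\le2.$$

*Assume that $r=0$, or that $r>0$ and $c_{N_1N_2}=0$ for $N_1>N_2$. Let $X=\sup_t\|w\|_{H^r}$ and suppose $\|F\|_{H^r}\lessapprox b^2X$. If $C_0$ is large, then on every $\langle N_3\rangle$-short interval $I$ the profile $g=e^{it\omega}w$ satisfies*

$$\|P_{N_3}g\|_{V^2(I)}\lesssim\langle N_3\rangle^{-r}X,\qquad\operatorname{var}_IP_{N_3}g\lessapprox\kappa\min(1,N_3)^{1/2}\langle N_3\rangle^{-r}X.\tag{5.3}$$

*Proof.* Let $Y$ be the supremum of $\langle N_3\rangle^r\|P_{N_3}g\|_{V^2(I)}$ over all such $N_3$ and $I$. It is finite because of the truncation. By duality, the variation is bounded by the supremum of $\int_I\langle\partial_tP_{N_3}g,\phi\rangle$ over step functions with $\|\phi\|_{V^2}\le3$. For these,

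$$\|\mathcal JP_{N_3}\phi\|_{V^2}\lesssim\min(1,N_3)^{1/2}\langle N_3\rangle^{3/2}.$$

The term $F$ is controlled by $\int_Ib^2\le\kappa^2\langle N_3\rangle^{-3/2}$. For each quadratic term, split $I$ into $O((N/\langle N_3\rangle)^{3/2})$ $N$-short intervals and apply Proposition 5.2. Up to logarithms, the result is

$$\kappa\min(1,N_3)^{1/2}\,\varpi\langle N_1\rangle^{-10}\langle N_2\rangle^{-r}Y.$$

If $r>0$, then $N_3\lesssim N_2$. By (5.2), the second bound in (5.3) holds with $X+Y$ in place of $X$. Thus $Y\le CX+CL^C\kappa(X+Y)$, and $Y\lesssim X$. ∎

### 5.2 The modified energies

**Proposition 5.4.** *If $C_0$ is large and $\varepsilon$ is small, then on $[0,T']$*

$$\|z(t)\|_{H^r}\lesssim\|z(0)\|_{H^r}\quad(r=s_k,s_{k+1}),\qquad\|(z-z')(t)\|_{L^2}\lesssim\|(z-z')(0)\|_{L^2},\tag{5.4}$$

$$\|e^{it\omega}z-z(0)\|_{V^2([0,T'];H^{s_k-2})}\lessapprox\kappa\|z(0)\|_{H^{s_k}}.\tag{5.5}$$

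*Proof.* Let $j\in\{k,k+1\}$, $r=s_j$ and $z_a=\partial_t^az$.

**Part 1 (Time derivatives).** By Leibniz' rule and interpolation, (2.2) holds with $X=H^\sigma$, $0\le\sigma\le2$, if the other factors are measured in $Z^{(2)}$. Induction on $a$ gives

$$
\begin{aligned}
\|z_a-\mathcal J^az\|_{Z^{(\ell-2a)}}&\lessapprox b^2&&(2a\le\ell),\\
\|z_a-\mathcal J^az\|_{H^{r-3a/2}}&\lessapprox b\|z\|_{H^r}&&(a\le j).
\end{aligned}\tag{5.6}
$$

The first bound follows directly from (2.2). For the second, distribute the time and integer space derivatives in $\partial_t^a\mathcal N(z)$. Give the factor $\partial_x^{a'}z_{a''}$ the weight $|a'|+3a''/2$, and put a factor of largest weight in $L^2$ or $H^{1/2}$. Every other factor has weight at most $r/2$, hence $|a'|+2a''\le j\le\ell-2$. The first bound controls it in $Z^{(2)}$.

The same argument gives $\|\sum_{n\ge3}\mathcal N_n(z,\dots,z)\|_{H^r}\lessapprox b^2\|z\|_{H^r}$. By the symmetry of $\mathcal N_2$, Lemma 5.3 applies with $w=v=z$.

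**Part 2 (The energy identity).** Let $\mathsf S=H''(z)$ and

$$E=H(z)+\langle\mathsf Sz_j,z_j\rangle.$$

By (5.6), $E\approx\|z\|_{H^r}^2$. We have $\partial_tz_j=\mathcal J(\mathsf Sz_j+F_j)$, where $F_j=\partial_t^j\mathcal N(z)-\mathcal N'(z)z_j$ involves only $z_0,\dots,z_{j-1}$. Since $\mathcal J$ is skew,

$$\dot E=\langle\dot{\mathsf S}z_j,z_j\rangle+2\langle\mathsf Sz_j,\mathcal JF_j\rangle.$$

In each term of $F_j$, put the factor with the most time derivatives in $H^{3/2}$ and the others in $Z^{(2)}$. By (5.6), $|\dot E-\mathcal C|\lessapprox b^2\|z\|_{H^r}^2$, where

$$\mathcal C=2\mathcal T(\mathcal Jz,\mathcal J^jz,\mathcal J^jz)-2\sum_{a=1}^{j-1}\binom ja\mathcal T(\mathcal J^az,\mathcal J^{j-a}z,\mathcal J^{j+1}z).$$

In each term the three powers of $\mathcal J$ are at least $1$ and add up to $2j+1$. On a dyadic triple they contribute at most $\langle M\rangle^{3/2}N^{2r}$.

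Put the lowest frequency in the first slot of Proposition 5.2, use (5.3) for the other two, and sum over $O(N^{3/2})$ short intervals. By (5.2),

$$\Big|\int_0^t\mathcal C\Big|\lessapprox\kappa\sup\|z\|_{H^r}^2.$$

Since $\int b^2\lesssim\kappa^2$, the first estimate in (5.4) follows.

**Part 3 (Differences).** Let $d=z-z'$ and $\bar{\mathsf S}=\int_0^1H''(z'+\theta d)\,d\theta$. Then $\partial_td=\mathcal J\bar{\mathsf S}d$, and

$$\|\bar{\mathsf S}-1-\mathcal N_2(z+z',\cdot)\|_{L^2\to L^2}\lessapprox b^2.$$

So Lemma 5.3 applies with $w=d$ and $r=0$. Moreover,

$$\Big|\frac d{dt}\langle\bar{\mathsf S}d,d\rangle-\mathcal T(\mathcal J(z+z'),d,d)\Big|\lessapprox b^2\|d\|_{L^2}^2.$$

Integrate as in Part 2, with $z+z'$ in the first slot. This proves the second estimate in (5.4).

**Part 4 (The profile).** Add the second bound in (5.3), with $r=s_k$, over $O(\langle N_3\rangle^{3/2})$ intervals. Since $\sum_{N_3}\min(1,N_3)^{1/2}\langle N_3\rangle^{-1/2}<\infty$, we obtain (5.5). ∎

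### 5.3 Proof of Theorem 1.1

Choose $k$ with $s_k\le s<s_{k+1}$. The symmetry $(t,\psi,U)\mapsto(-t,-\psi,-U)$ reduces the proof to $t\ge0$.

**Part 1 (The uniform bounds).** Let $z_0$ have compact Fourier support, and take $R$ large. The solution $z^R$ of (5.1) is controlled for short times, and the norm defining control is continuous in $T'$. For large $C_0$, (5.5) improves the bound $4\varepsilon$ to $2\varepsilon$. Thus $z^R$ exists on $[0,T]$ and satisfies (5.4) and (5.5).

**Part 2 (Convergence and uniqueness).** For $R<R'$, the difference $d=z^R-z^{R'}$ solves $\partial_td=-i\omega\bar{\mathsf S}d+O_{L^2}(R^{-1})$. By (2.2), $\partial_t\bar{\mathsf S}$ is bounded on $L^2$. Gronwall's lemma for $\langle\bar{\mathsf S}d,d\rangle$ shows that $z^R$ converges in $C([0,T];L^2)$, hence in $C([0,T];H^s)$. The limit solves (2.1) and inherits the bounds. The same computation without the error term proves uniqueness.

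**Part 3 (General data).** We use the Bona–Smith argument in its frequency envelope form [ABITZ]. Let $z^n$ be the solution with datum $\Pi_{2^n}z_0$, $n\ge0$, and put $z^{-1}=0$. Fix $0<\sigma<\min(s,s_{k+1}-s)$ and set

$$c_n=\sum_{n'}2^{-\sigma|n-n'|}\|z^{n'}(0)-z^{n'-1}(0)\|_{H^s}.$$

Then $\sum c_n^2\lesssim\|z_0\|_{H^s}^2$. By (5.4), uniformly in time,

$$\|z^n-z^{n-1}\|_{L^2}\lesssim2^{-ns}c_n,\qquad\|z^n-z^{n-1}\|_{H^{s_{k+1}}}\lesssim2^{n(s_{k+1}-s)}c_n.$$

These differences are therefore almost orthogonal in $H^s$. Hence $z^n$ converges in $C([0,T];H^s)$ to a solution bounded by $C\|z_0\|_{H^s}$. The $C^1$ regularity follows from (2.2) with $Z=H^s$. The second bound in (1.2) follows from (5.5), for large $C_0$. ∎

## 6. Resonant chains and proof of Theorem 1.2

We work along the direction $\mathbf e^\perp$. There $\omega=\omega_0(r)=\sqrt{r+r^3}$ is increasing, and $\nabla\omega$ is parallel to $\mathbf e^\perp$.

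**Part 1 (The chain).** By (3.2) with $w=0$, the resonances $r_1\le r_2$, $r_3=r_1+r_2$ on this line are given by

$$\Sigma^2=\frac{4(1-\mathsf p)^2}{9\mathsf p-4},\qquad\frac49<\mathsf p\le\frac12.$$

As $\mathsf p$ decreases, $\Sigma$ increases, $r_2$ increases from $1/\sqrt2$ to $\infty$, and $r_1$ decreases from $1/\sqrt2$ to $0$. Each of $r_1,r_2,r_3$ therefore determines the resonance.

Let $k_0=1$, and let $(l_j,k_j,k_{j+1})$ be the resonance with $r_2=k_j$. Since $k_{j+1}^2-k_j^2\in[\frac89,\frac32]$, we have $k_j\approx(1+j)^{1/2}$ and $l_j\approx1/k_j$. Fix a large $n$ and set

$$\mathfrak M=\{k_0,\dots,k_n,l_0,\dots,l_{n-1}\}.$$

A resonance with two entries in $\mathfrak M$ has $r_1=l_j$ or $r_2=k_j$ for some $j<n$. So it is one of the $n$ triads of the chain.

**Part 2 (The amplitude system).** Insert $\sum_{k\in\mathfrak M}\mathsf A_k(t)e^{i(k\mathbf e^\perp\cdot x-\omega_0(k)t)}$ into the quadratic part of (2.1), and keep the resonant terms. In the variables $c_k=\omega_0(k)^{-1/2}\mathsf A_k$, this defines the system

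$$i\dot c_k=\frac{\partial}{\partial\bar c_k}\sum_{j<n}\gamma_j\big(c_{l_j}c_{k_j}\bar c_{k_{j+1}}+\text{c.c.}\big).$$

Here $\gamma_j=4m\,(\omega_0(l_j)\omega_0(k_j)\omega_0(k_{j+1}))^{1/2}$, with $m$ evaluated on the $j$-th triad. On this triad $\Gamma=2(\rho^--\rho^+)\omega_0(l_j)\omega_0(k_j)$, so $\gamma_j\approx k_j^{1/4}$.

We look for solutions $c_{k_j}=\mathsf x_j$, $c_{l_j}=i\mathsf y_j$ with $\mathsf x,\mathsf y$ real:

$$\dot{\mathsf x}_j=\gamma_{j-1}\mathsf y_{j-1}\mathsf x_{j-1}-\gamma_j\mathsf y_j\mathsf x_{j+1},\qquad\dot{\mathsf y}_j=-\gamma_j\mathsf x_j\mathsf x_{j+1}.$$

Terms with an index outside the chain are omitted. Take

$$\mathsf x(0)=(\mu,0,\dots,0),\qquad\gamma_j\mathsf y_j(0)=\sqrt{(j+1)(n-j)}.$$

If $\mathsf y$ is frozen, the solution is $\mathsf x_j=\mu\binom nj^{1/2}\cos^{n-j}t\,\sin^jt$. It equals $(0,\dots,0,\mu)$ at $t=\pi/2$.

In the full system $|\mathsf x|=\mu$ is conserved, so $\gamma_j\mathsf y_j$ changes by $O(n^{1/4}\mu^2)$ on $[0,\pi/2]$. The frozen flow is orthogonal, so the error in $\mathsf x$ is $O(n^{1/4}\mu^3)$. With $\mu=cn^{-1/8}$ we obtain

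$$|\mathsf A_{k_n}(\pi/2)|\gtrsim1,\qquad\sum_{k\in\mathfrak M}(1+k^{-1})|\mathsf A_k(0)|^2\lesssim n^3.\tag{6.1}$$

Initially, only frequencies $k\le1$ are excited.

**Part 3 (The approximate solution).** Let $R\gg1$ and $0<\mathfrak e\le1$. Set

$$a=(\mathfrak e/R)^4,\qquad X=R^{-1}\big(a\,x\cdot\mathbf e^\perp,\ a^{1/2}x\cdot\mathbf e\big).$$

Fix $\phi\in C_c^\infty(\mathbb R^2;[0,1])$ equal to $1$ on the unit ball. For $0\le t\le\pi/(2a)$, define

$$A_k(t,x)=a\phi(X)\,\mathsf A_k\big(a\phi(X)t\big),\qquad u_1=\sum_{k\in\mathfrak M}A_ke^{i(k\mathbf e^\perp\cdot x-\omega_0(k)t)}.$$

For each $x$, the $A_k$ solve the amplitude system. In Parts 3 and 4, constants may depend on $n$ but not on $R$ or $\mathfrak e$. We have $\|A_k\|_{L^2}\lesssim\mathfrak e$ and $\|A_k\|_{\mathcal A}\lesssim a$. In both norms, a Fourier weight $|\zeta\cdot\mathbf e^\perp|$ gains $a/R$, and $|\zeta|^\sigma$ gains $(a^{1/2}/R)^\sigma$.

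We estimate the residual of $u_1$ in $L^2$.

- The bound $|\omega(k\mathbf e^\perp+\zeta)-\omega_0(k)|\lesssim|\zeta\cdot\mathbf e^\perp|+|\zeta|^2$ makes the linear error $O(a\mathfrak e/R)$.
- The quadratic symbol $\omega m$ differs from its value at the carrier frequencies by $O(|\zeta|^{1/2}+|\zeta|^{3/2})$, where $\zeta$ is the displacement from them. Its value is $0$ when the carriers add up to zero, because $m$ is bounded. Freezing the symbol costs $O(a^{5/4}\mathfrak e)$.
- By (2.2) with $Z=\mathcal A$, the higher terms are $O(a^2\mathfrak e)$.

The resonant quadratic terms cancel against $\partial_tA_k$. Each other quadratic term has the form $Be^{i(k\mathbf e^\perp\cdot x-\Omega t)}$, where $k\ne0$, $\Omega\ne\omega_0(|k|)$, and $B$ is a multiple of a product of two amplitudes or their conjugates. We remove it by adding the same term, divided by $i(\omega_0(|k|)-\Omega)$, to $u_1$. These correctors are $O(a\mathfrak e)$ in $H^s$ and $O(a^2)$ in $\mathcal A$, and the new errors are $O(a^{3/2}\mathfrak e)$.

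Since $a^{1/4}\le1/R$, the corrected function $u$ satisfies

$$\partial_tu=-i\omega\nabla H(u)+\mathrm{Res},\qquad\|\mathrm{Res}\|_{L^2}\lesssim\frac{a\mathfrak e}R,\qquad\|u\|_{\mathcal A}+\|\partial_tu\|_{\mathcal A}\lesssim a.\tag{6.2}$$

**Part 4 (Relative energy).** Suppose that $z$ solves (2.1) on $[0,\pi/(2a)]$, with $z(0)=u(0)$ and $\|z\|_{H^s}\le r_0$. Put $d=z-u$ and

$$\mathcal E=H(z)-H(u)-\langle\nabla H(u),d\rangle.$$

If $r_0$ is small, independently of $n$, and $R$ is large, then (2.2) gives $\mathcal E\approx\|d\|_{L^2}^2$. Conservation of $H(z)$ and skew-symmetry of $i\omega$ give

$$\dot{\mathcal E}=\langle\partial_tu,\nabla H(z)-\nabla H(u)-H''(u)d\rangle-\langle\mathrm{Res},\nabla H(z)-\nabla H(u)\rangle.$$

The first term is $\int_0^1(1-\theta)H'''(u+\theta d)[\partial_tu,d,d]\,d\theta$. By symmetry and (2.2), it is $O(\|\partial_tu\|_{\mathcal A}\|d\|_{L^2}^2)$. Now (6.2) and Gronwall's lemma give

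$$\|d(t)\|_{L^2}\le C_n\mathfrak e/R,\qquad0\le t\le\pi/(2a).\tag{6.3}$$

**Part 5 (Conclusion).** Take $R$ large in terms of $n$ and $s$. The packets in $u$ are then concentrated near distinct nonzero frequencies. By (6.1),

$$\|z(0)\|_{H^s}+\|\psi(0)\|_{L^2}\le C_sn^{3/2}\mathfrak e,$$

and the part of $u(\pi/(2a))$ with $|\xi|\ge k_n/2$ has $L^2$ norm at least $c\mathfrak e$. By (6.3),

$$\|z(\pi/(2a))\|_{H^s}\ge c_sn^{s/2}\mathfrak e.$$

The constants $c_s,C_s$ do not depend on $n$. Given $A$, choose $n$ with $c_sn^{(s-3)/2}>AC_s$. Then choose $R$, and set $\mathfrak e=\varepsilon/(C_sn^{3/2})$. The final norm exceeds $A\varepsilon$, and the time $\pi/(2a)$ equals $C_A\varepsilon^{-4}$. ∎

## 7. Degenerate resonances and proof of Theorem 1.3

We use a resonance $(\xi_j^0,\iota_j)$ in which $\xi_1^0$ and $\xi_2^0$ have the same direction. For small $\delta$, we find a symmetric convex set $\mathcal Q$, shrinking to $0$, and a subset $\mathcal Q'$ with $|\mathcal Q'|^{1/2}\approx\delta^{1-1/p}$, such that

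$$|\Phi|\lesssim\delta\quad\text{if}\quad\xi_j=\xi_j^0+\zeta_j,\quad\zeta_1,\zeta_2\in\mathcal Q,\quad\zeta_1+\zeta_2\in\mathcal Q'.\tag{7.1}$$

**Part 1 (The frequency sets).** For $p=2$, take the total resonance of Proposition 3.1(iii). Let $\mathcal Q=\mathcal Q'$ be the disc of radius $\delta^{1/2}$.

For $p=3$, note that $\omega(2\xi)=2\omega(\xi)$ on the circle $r=1/\sqrt2$. On this circle, the lower right entry of (3.1) equals $4\mathsf W_*>0$ at $\vartheta=0$, and $4(\mathsf W_*-\mathsf W)\le0$ at $\vartheta=\pi/2$. So it vanishes at some $\xi_*$. Take $\xi_1^0=\xi_2^0=\xi_*$ and

$$\mathcal Q=\{|\zeta\cdot\hat\xi_*|\le\delta^{2/3},\ |\zeta\cdot\hat\xi_*^\perp|\le\delta^{1/3}\}.$$

On $\xi_*+\mathcal Q$, the function $\omega$ is affine up to $O(\delta)$. Hence $\Phi=\varphi(\zeta_1+\zeta_2)+O(\delta)$, where

$$\varphi(\zeta)=2\omega(\xi_*)+\nabla\omega(\xi_*)\cdot\zeta-\omega(2\xi_*+\zeta).$$

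The vector $\nabla\varphi(0)$ is normal to the circle, and it is nonzero by Proposition 3.1(iii). So $\mathcal Q'=\mathcal Q\cap\{|\varphi|\le\delta\}$ has area $\approx\delta^{4/3}$.

**Part 2 (The coupling).** Let $\mathsf c=\hat\xi_1^0\cdot\mathbf e$. At the resonance,

$$\tfrac12\Gamma=(\rho^--\rho^+)(\tau_1\tau_2-2\mathsf W\mathsf c^2r_1r_2)+2\rho^+\rho^-U\mathsf c\,(\tau_1r_2+\tau_2r_1).$$

Replacing every $\xi_j^0$ by $-\xi_j^0$ preserves the geometry of Part 1 and changes only the sign of the last term. If that term vanishes, then $\mathsf W\mathsf c^2=0$ or $\tau_1\tau_2<0$, so the first term is nonzero. We may therefore assume $m\ne0$ at the resonance.

**Part 3 (Contradiction).** Let $z_0=u_1+u_2$, where

$$\widehat{u_j^{\iota_j}}=c_s\varepsilon|\mathcal Q|^{-1/2}1_{\xi_j^0+\mathcal Q}$$

and $c_s$ is small enough that $\|z_0\|_{H^s}\le\varepsilon$. Let $\phi$ be the free wave for which $\phi_1=i\omega\phi$ satisfies

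$$\widehat{\phi_1^{\iota_3}}(0)=|\mathcal Q'|^{-1/2}1_{\xi_3^0-\mathcal Q'}.$$

Then $\|\phi\|_{L^2}\approx1$ and $\|\phi_1\|_{\mathcal A}=|\mathcal Q'|^{1/2}$. Moreover, $\phi$ is orthogonal to $z_{\rm lin}=e^{-it\omega}z_0$.

Only the chosen resonance and its conjugate contribute to $\mathcal T(z_{\rm lin},z_{\rm lin},\phi_1)$. We have $|\mathcal Q\cap(\zeta-\mathcal Q)|\ge|\mathcal Q|/4$ for $\zeta\in\mathcal Q$. By (7.1), this quantity therefore has constant sign and modulus $\gtrsim\varepsilon^2|\mathcal Q'|^{1/2}$ for $0\le t\le c_1/\delta$.

Suppose that $\|z-z_{\rm lin}\|_{H^2}\le c\varepsilon$ on this interval. By (2.2) with $Z=\mathcal A$,

$$\frac d{dt}\langle z,\phi\rangle=\langle\mathcal N(z),\phi_1\rangle=\mathcal T(z_{\rm lin},z_{\rm lin},\phi_1)+O\big((c+\varepsilon)\varepsilon^2|\mathcal Q'|^{1/2}\big).$$

For small $c$ and $\varepsilon$, integration gives $\varepsilon\gtrsim\varepsilon^2\delta^{-1/p}$. This fails if $\delta^{-1}$ is a large multiple of $\varepsilon^{-p}$. ∎
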